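\documentclass[a4paper,11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{claim}{Claim}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\dd}{\mathrm d}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sp}{\mathbb S^3}
\newcommand{\cyl}{\mathcal C}
\newcommand{\ends}{\mathcal E}
\newcommand{\Ar}{A_{\mathrm{ref}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\HS}{HS}

\title{Global solutions for the Stochastic Yang--Mills Flow\\ in dimension four}
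\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\small\noindent\textit{Keywords---} Stochastic quantisation, Yang--Mills flow, energy-critical SPDE, bubbling

\noindent\textit{Mathematics Subject Classification---} 60H15, 58E15, 35K55, 81T13}

\begin{abstract}
We study the Langevin dynamics of the Yang--Mills functional over a closed Riemannian four-manifold. The noise is white in time and is smoothed in space by the covariant heat kernel. For every compact structure group, every bundle and every smooth initial connection, we prove that there is a unique solution and that it stays smooth for all times. Neither the energy nor the noise is assumed to be small. This extends Waldron's long-time existence theorem to the stochastic case. The proof builds on Hocquet's stochastic version of Struwe's method. It shows that the second moment of a concentrating bubble is almost conserved, which prevents collapse in finite time.
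\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Motivations}
Let $(X,g)$ be a closed Riemannian four-manifold and $P\to X$ a principal bundle with compact structure group. The subject of this article is the long-time solvability of the It\^o equation
\begin{equation}\label{SYM}
\dd A=-D_A^*F_A\,\dd t+\nu\,e^{-\kappa\Delta_A}\dd W,\qquad A(0)=A_0 .
\end{equation}
The unknown $A$ is a connection on $P$ with curvature $F_A$. The operator $\Delta_A=\nabla_A^*\nabla_A$ acts on $\ad P$-valued one-forms, and $W$ is a cylindrical Wiener process on the $L^2$ space of such forms. The constants $\nu\geq0$ and $\kappa>0$ are arbitrary. We prove that \eqref{SYM} does not explode (Theorem \ref{thm:global}). This follows from a curvature bound which holds for a larger class of noises (Theorem \ref{thm:curv}).

Parisi and Wu \cite{PW} proposed to quantise gauge fields through their Langevin dynamics. Bern, Halpern, Sadun and Taubes \cite{BHST} regularised this dynamics by applying a function of $\Delta_A$ to the noise, which preserves gauge covariance. The heat kernel version \eqref{SYM} appears in \cite{BHK}. The scheme is meant to be non-perturbative, and the first question it raises is whether the process exists for all times. As far as we know, this question was open in dimension four. The rigorous theory has concentrated on lower dimensions, where even white noise can be treated: see \cite{CCHS2,CCHS3} for local solutions in dimensions two and three, and \cite{BCHZ} for the construction of the two-dimensional Yang--Mills--Higgs measure.

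\paragraph{Criticality and bubbling}
In dimension four the energy $\frac12\int|F_A|^2$ is scale invariant, like the Dirichlet energy on a surface. However smooth the noise is, the energy bound therefore allows an instanton to shrink to a point. For $\nu=0$, Struwe \cite{St94} adapted his theory of the harmonic map flow \cite{St85} and showed that concentration of energy is the only obstruction to long-time existence. The uniqueness of his weak solutions is studied in \cite{CH}.

The harmonic map flow does concentrate in finite time \cite{CDY}. Waldron \cite{Wa} proved that the Yang--Mills flow does not, although it may do so in infinite time \cite{SWZ}. His proof combines a weighted energy identity, which comes from the tracelessness of the stress-energy tensor, with sharp decay estimates for $F_A$ and $D_A^*F_A$ on the neck that surrounds a bubble.

\paragraph{Struwe's method in the presence of noise}
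Hocquet \cite{Ho} constructed Struwe-like solutions of the stochastic harmonic map flow. His idea is to run Struwe's argument on It\^o identities for the localised energy and for the $L^2$ norm of the tension. Where the local energy is small, the critical term is absorbed by the dissipation. A finite family of cut-off functions reduces suprema in space to finitely many martingales. The corresponding identities for \eqref{SYM} are gauge invariant, and they are the basis of our proof.

In \cite{Ho} this method bounds the number of bubbles. To exclude bubbles we follow Waldron's general plan: the outer scale, the use of the stress-energy tensor and the decay rates on the neck all come from \cite{Wa}. His theorem and his parabolic estimates concern deterministic solutions, and we use neither. We insert suitable weights in the two It\^o identities instead, and obtain the decay rates in an integrated form from covariant Hardy-type inequalities.

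A further difficulty is that the position, scale and time of a bubble depend on the future of the path. We deal with it by controlling all increments of exponentially many martingales at each scale. The resulting logarithmic loss is no worse than the one already present in the neck estimates.

\subsection{Notation and settings}
We fix an invariant inner product on the Lie algebra and a smooth connection $\Ar$, which is used to define the Sobolev spaces $H^k$ and $W^{k,p}$. We write $F,D,\nabla$ for $F_A,D_A,\nabla_A$, and call
\[\psi:=D^*F\]
the tension. Recall that $DF=0$ and $D^*\psi=0$. The symbol $*$ between two tensors stands for a bilinear contraction with smooth coefficients. The linearisation of $A\mapsto\psi$ is
\[Hb=D^*Db+F*b .\]
The norm of $L^p(X)$ is $\|\cdot\|_p$. Outside an integral, $\ip\cdot\cdot$ is the inner product of $L^2(X)$. By Kato's inequality $|\nabla|b||\leq|\nabla b|$, the first-order Sobolev, trace and Hardy inequalities hold for $\nabla_A$ with constants independent of $A$. We use this without further comment.

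We work on a filtered probability space satisfying the usual conditions, and write $W=\sum_kB_ke_k$, with independent Brownian motions $B_k$ and an orthonormal basis $(e_k)$. Equation \eqref{SYM} is a particular case of
\begin{equation}\label{GEN}
\dd A=-\psi\,\dd t+\sum_k\sigma_k\,\dd B_k ,
\end{equation}
where the $\sigma_k$ are progressively measurable one-forms. We regard $\sigma=(\sigma_k)$ as an $\ell^2$-valued form, so that $|\sigma|^2=\sum_k|\sigma_k|^2$. Our assumption on the noise is that, for a deterministic constant $C_\sigma$,
\begin{equation}\label{N}
\|\sigma\|_\infty+\|\Delta_A\sigma\|_2\leq C_\sigma .
\end{equation}
The letters $c,C$ denote positive constants which may depend on $X$, $P$ and the parameters of the noise.

\subsection{Notion of solution and main results}
\begin{definition}
A \emph{local solution} of \eqref{GEN} is a pair $(A,\tau)$ such that:
\begin{enumerate}
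\item[(i)] $\tau$ is the limit of an increasing sequence of bounded stopping times $\tau_j<\tau$;
\item[(ii)] $A$ is adapted and, for every $k$, almost surely $A-\Ar\in C([0,\tau);H^k)$ and $\sigma$ is locally bounded on $[0,\tau)$ with values in $\ell^2(H^k)$;
\item[(iii)] the integrated form of \eqref{GEN} holds on $[0,\tau)$ in every $H^k$.
\end{enumerate}
The solution is \emph{global} if $\tau=\infty$ almost surely.
\end{definition}

\begin{theorem}\label{thm:global}
Let $\nu\geq0$, $\kappa>0$, and let $A_0$ be a smooth connection on $P$. Then \eqref{SYM} has a global solution, and every local solution is a restriction of it. For all $T>0$,
\begin{equation}\label{energy}
\E\Big[\sup_{t\leq T}\|F(t)\|_2^2+\int_0^T\|\psi\|_2^2\,\dd t\Big]\leq C\big(1+\|F_{A_0}\|_2^2+T^2\big).
\end{equation}
\end{theorem}

\begin{theorem}[No bubbling]\label{thm:curv}
Let $(A,\tau)$ be a local solution of \eqref{GEN} which starts from a smooth deterministic connection and satisfies \eqref{N}. Then, almost surely on $\{\tau<\infty\}$,
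\[\sup_{t<\tau}\big(\|\nabla F(t)\|_2+\|F(t)\|_4\big)<\infty .\]
\end{theorem}

\begin{remark}
For $\nu=0$, Theorem \ref{thm:global} is Waldron's theorem. The cut-off $\kappa$ is fixed, and we claim nothing about the limits $\kappa\to0$ or $t\to\infty$. Condition \eqref{N} is gauge invariant. It does not cover a noise that is additive in a fixed gauge.
\end{remark}

\paragraph{Outline of the paper}
Section \ref{sec:prelim} contains the inequalities for a fixed connection, a martingale estimate and the local theory. Theorem \ref{thm:curv} is proved in Section \ref{sec:curv} in four steps, the main one being Proposition \ref{pro:moment}. Theorem \ref{thm:global} is deduced in Section \ref{sec:global}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Bounds on the noise}
\begin{lemma}\label{lem:noise}
The coefficients $\sigma_k=\nu e^{-\kappa\Delta_A}e_k$ satisfy \eqref{N} uniformly in $A$. Moreover, \eqref{N} always implies
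\begin{equation}\label{noise2}
\|\nabla^2\sigma\|_2+\|\nabla\sigma\|_4^2\leq C(1+\|F\|_2).
\end{equation}
\end{lemma}
\begin{proof}
The kernel of $e^{-t\Delta_A}$ is bounded in operator norm by the scalar heat kernel of $X$ \cite{HSU}. This bounds $\|\sigma\|_\infty$ and the Hilbert--Schmidt norm of $e^{-\kappa\Delta_A/2}$. By the spectral theorem, each operator $\Delta_A^je^{-\kappa\Delta_A}$ is then Hilbert--Schmidt on $L^2$, uniformly in $A$. This gives \eqref{N}.

One integration by parts gives $\|\nabla\sigma\|_4^2\leq C\|\sigma\|_\infty\|\nabla^2\sigma\|_2$. Next, commute the derivatives in one factor of $|\nabla^2\sigma|^2$ and integrate by parts twice:
\[\|\nabla^2\sigma\|_2^2\leq\|\Delta_A\sigma\|_2^2+C\int_X(1+|F|)\big(|\nabla\sigma|^2+|\sigma||\nabla^2\sigma|\big)\leq C+C(1+\|F\|_2)\|\nabla^2\sigma\|_2 .\]
These two bounds imply \eqref{noise2}.
\end{proof}

\subsection{Inequalities on the three-sphere}
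The first inequality below is a twisted form of the Gallot--Meyer estimate \cite{GM}. The second replaces the fact that, for the trivial connection, a divergence has mean zero.

\begin{lemma}\label{lem:sphere}
Consider a smooth connection over the round sphere $\Sp$, with curvature $F$, and let $\|\cdot\|$ be the norm of $L^2(\Sp)$. Every one-form $b$ with values in the adjoint bundle satisfies
\begin{equation}\label{S1}
\|\nabla b\|^2+\tfrac13\|\dv b\|^2+C\int_{\Sp}|F||b|^2\geq2\|b\|^2 .
\end{equation}
If $\|F\|_{L^3}$ is small enough, then for every section $\beta$ we also have
\begin{equation}\label{S2}
\Big|\int_{\Sp}\ip\beta{\dv b}\Big|\leq\|\nabla\beta\|\,\|\dv b\|+C\|F\|_{L^3}\|\beta\|\,\|b\| .
\end{equation}
\end{lemma}
\begin{proof}
The Weitzenb\"ock formula reads
\begin{equation}\label{WS}
\|Db\|^2+\|\dv b\|^2=\|\nabla b\|^2+2\|b\|^2+O\Big(\int|F||b|^2\Big).
\end{equation}
Keeping only the antisymmetric and trace parts of $\nabla b$, we have $|\nabla b|^2\geq\frac12|Db|^2+\frac13|\dv b|^2$. Eliminating $\|Db\|^2$ gives \eqref{S1}.

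Split $\beta=\beta'+\beta''$ according to the spectrum of $\nabla^*\nabla$ in $[0,1]$ and in $(1,\infty)$. Then $\|\beta''\|\leq\|\nabla\beta\|$, which accounts for the first term in \eqref{S2}. The form $u=\nabla\beta'$ satisfies $\|\dv u\|\leq\|u\|\leq\|\beta\|$, and
\[\|Du\|=\|[F,\beta']\|\leq C\|F\|_{L^3}\|\beta'\|_{L^6}\leq C\|F\|_{L^3}\|\beta\| .\]
Thus \eqref{WS} gives
\[\|\nabla u\|^2+\|u\|^2\leq C\|F\|_{L^3}^2\|\beta\|^2+C\|F\|_{L^3}(\|\nabla u\|^2+\|u\|^2).\]
Hence $\|u\|\leq C\|F\|_{L^3}\|\beta\|$. Since $\int\ip{\beta'}{\dv b}=-\int\ip ub$, the result follows.
\end{proof}

\subsection{Weighted inequalities on necks}\label{sec:neck}
Fix a smooth connection on $P$, a point $x\in X$ and $\lambda>0$. Put
\[r=\operatorname{dist}(x,\cdot),\qquad s=\log(r/\lambda).\]
A prime denotes $\dd/\dd s$, and $\iota_s$ is contraction with $\partial_s$. Polar coordinates identify a punctured ball with a part of the cylinder $\mathbb R\times\Sp$. The metric $\tilde g=r^{-2}g$ has the form $\dd s^2+g_s$, and it differs from the round product metric $g_0$ by $O(r^2)$ in $C^1$. In integrals marked $\int_\cyl$ or $\int_\ends$, the norms and the volume are those of $\tilde g$, and $\nabla$ is defined by $A$ and $g_0$. We let $\cyl_s=[s-1,s+1]\times\Sp$.

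Set $a:=r^2\psi$, and let $\tilde D^*$ be the adjoint of $D$ for $\tilde g$. The Hodge star on two-forms is conformally invariant, so
\begin{equation}\label{cyl1}
DF=0,\qquad\tilde D^*F=a,\qquad\tilde D^*a=0 .
\end{equation}
For a compactly supported Lipschitz function $h=h(s)$, we have
\begin{equation}\label{cyl2}
\int_\cyl h|F|^2=\int_Xh|F|^2,\qquad\int_\cyl h|a|^2=\int_Xhr^2|\psi|^2,\qquad\ip{\iota_{\nabla h}F}\psi=\int_\cyl r^{-2}h'\ip{\iota_sF}a .
\end{equation}

Given $\ell>0$, let $\chi(s)$ be equal to $1$ on $[-1,\ell+1]$, equal to $0$ outside $[-2,\ell+2]$, and affine in between. The \emph{ends} are
\[\ends=\big([-2,0]\cup[\ell,\ell+2]\big)\times\Sp .\]
A continuous function $\eta:[-2,\ell+2]\to(0,2]$ is \emph{admissible} if $\eta(s)\leq10\,\eta(s')$ whenever $|s-s'|\leq1$, and
\begin{equation}\label{small}
r+\|F\|_{L^2(\cyl_s)}\leq\epsilon_1\eta(s)\qquad\text{for }-2\leq s\leq\ell+2 .
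\end{equation}
The constant $\epsilon_1>0$ depends only on $X$ and $P$, and is taken small enough for the proofs below. If $\eta$ is admissible and the form $b$ is supported in $\{-2\leq s\leq\ell+2\}$, the Sobolev inequality on unit cylinders gives
\begin{equation}\label{Nb}
\mathcal N(b):=\int_\cyl\Big(|F||b|^2+r^2(|b|^2+|\nabla b|^2)\Big)\leq C\epsilon_1\int_\cyl\eta\,(|b|^2+|\nabla b|^2).
\end{equation}
Replacing $\tilde g$ by $g_0$ in a quadratic expression in $(b,\nabla b)$ changes its integral by $O(\mathcal N(b))$.

\begin{lemma}[Curvature]\label{lem:F}
Let $\eta\leq1$ be admissible, let $\varphi$ be Lipschitz with $|\varphi'|\leq2-\eta$, and set $v=\chi e^\varphi$. Then
\begin{equation}\label{Fsharp}
c\int_\cyl\eta\big(|vF|^2+|\nabla(vF)|^2\big)\leq-\int_\cyl(v^2)'\ip{\iota_sF}a+C\int_\cyl v^2|a|^2+C\int_\ends e^{2\varphi}|F|^2 .
\end{equation}
\end{lemma}
\begin{proof}
Let $G=vF$. By \eqref{cyl1}, $DG=v'\dd s\wedge F$ and $\tilde D^*G=va-v'\iota_sF$. Hence
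\begin{equation}\label{DG}
\int_\cyl|DG|^2+|\tilde D^*G|^2=\int_\cyl v'^2|F|^2+v^2|a|^2-(v^2)'\ip{\iota_sF}a .
\end{equation}
By the Weitzenb\"ock formula for $g_0$, the left side equals $\int_\cyl(|\nabla G|^2+2|G|^2)+O(\mathcal N(G))$.

Write $G=\dd s\wedge G_1+\star G_2$, where $G_1,G_2$ are one-forms on $\Sp$ and $\star$ is its Hodge star. The tangential part of $DG$ gives $\dv G_2=0$. The $\dd s$ component of $\tilde D^*G$ gives $|\dv G_1|\leq v|a|+Cr^2(|G|+|\nabla G|)$. Apply \eqref{S1} to $G_1$ and $G_2$ on each sphere, multiply by $1-\eta/4$, and integrate in $s$. The left side of \eqref{DG} is then seen to be at least
\[\int_\cyl\Big(\frac\eta4|\nabla G|^2+\Big(4-\frac\eta2\Big)|G|^2\Big)-C\int_\cyl v^2|a|^2-C\mathcal N(G).\]
Outside $\ends$ we have $v'^2|F|^2\leq(4-3\eta)|G|^2$, and on $\ends$ we have $v'^2\leq Ce^{2\varphi}$. We conclude by \eqref{Nb}.
\end{proof}

\begin{definition}
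Let $\lambda<r_+\leq\epsilon$ and $\ell=\log(r_+/\lambda)$. The connection has an \emph{$\epsilon$-neck on $[\lambda,r_+]$ around $x$} if $\|F\|_{L^2(\cyl_s)}\leq\epsilon$ for $-2\leq s\leq\ell+2$.
\end{definition}

\begin{corollary}\label{cor:neck}
Suppose that $A$ has an $\epsilon$-neck on $[\lambda,r_+]$, with $\epsilon\leq\epsilon_1/20$.
\begin{enumerate}
\item[(i)] For all $K\geq1$ and $R>0$,
\[\int_{K\lambda<r<r_+}\min\Big(r^2,\frac{R^4}{r^2}\Big)|F|^2\leq C\frac{\lambda^2}K+CR^4\big(\|\psi\|_2^2+r_+^{-2}\big).\]
\item[(ii)] Let $m(s)=e^{-s}+e^{s-\ell}$, and suppose that $\int_\cyl\chi^2m^{-2}|a|^2\leq\epsilon^2$. Then
\begin{align*}
r+\|F\|_{L^2(\cyl_s)}&\leq C\epsilon\,m(s)\qquad\text{for }-2\leq s\leq\ell+2,\\
\|F\|_{L^3(\{s\}\times\Sp)}&\leq C\epsilon\,m(s)\qquad\text{for }0\leq s\leq\ell .
\end{align*}
\end{enumerate}
\end{corollary}
\begin{proof}
The constant $\eta=1/2$ is admissible. If $|\varphi'|\leq3/2$, then $|(v^2)'|\leq Cve^\varphi$, so \eqref{Fsharp} and Young's inequality give
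\[\int_\cyl|vF|^2+|\nabla(vF)|^2\leq C\int_\cyl v^2|a|^2+C\epsilon^2\big(e^{2\varphi(0)}+e^{2\varphi(\ell)}\big).\]
For (i), take $e^{2\varphi}=\min\{r^3/(K\lambda),\,r^2,\,R^4/r^2\}$ and use \eqref{cyl2}.

For (ii), take $\varphi=-\frac32|s-s_1|$ with $s_1\in[0,\ell]$. Since $e^{2\varphi}m^2\leq m(s_1)^2$, we get $\|F\|_{H^1(\cyl_{s_1})}\leq C\epsilon\,m(s_1)$. The $L^3$ bound follows from the trace inequality. On the ends $m\geq1$, so the $L^2$ bound there is the hypothesis. Finally, $r=r_+e^{s-\ell}\leq\epsilon m$.
\end{proof}

The next lemma is a covariant relative of the Hardy--Leray inequality of Costin and Maz'ya for divergence-free fields \cite{CM}. The constraint $D^*\psi=0$ allows weights that grow almost like $r^4$. Without it, the limit would be $r^2$.

\begin{lemma}[Tension]\label{lem:T}
Let $\eta$ be admissible, and suppose that $\|F\|_{L^3(\{s\}\times\Sp)}\leq\epsilon_1\eta(s)$ for $0\leq s\leq\ell$. Let $\varphi'=\eta$, $v=\chi e^{-\varphi}$ and $w=r^4v^2$. Then
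\[\ip{w\psi}{H\psi}\geq c\int_\cyl\eta\,v^2|a|^2-C\int_\ends e^{-2\varphi}|a|^2 .\]
\end{lemma}
\begin{proof}
Write $b=va=b_0\,\dd s+b_T$ and $y=-v'a=y_0\,\dd s+y_T$. Let $\nabla^S$ be the derivative along the spheres, and $f=\dv b_T$ the spherical divergence. Outside $\ends$ we have $y=\eta b$, and on $\ends$ we have $|b|+|y|\leq Ce^{-\varphi}|a|$. Put
\[\mathcal B=\mathcal N(b)+\int_\ends e^{-2\varphi}|a|^2 .\]
Up to errors $O(\mathcal B)$, all the integrals below may be computed with $g_0$, and we do so.

\emph{An identity.} Let $u=r^2v$. At each point, the inner product of $D(u^2\psi)$ and $D\psi$ equals $|D(u\psi)|^2-|\dd u\wedge\psi|^2$. Here $u\psi=b$ and $\dd u\wedge\psi=\dd s\wedge(2b-y)$. Also $\int_Xw|F||\psi|^2=\int_\cyl|F||b|^2$. Conformal invariance and the Weitzenb\"ock formula therefore give
\[\ip{w\psi}{H\psi}=\int\Big(|\nabla b|^2+2|b_T|^2-|\nabla_sb_0+f|^2-|2b_T-y_T|^2\Big)+O(\mathcal B).\]
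The equation $\tilde D^*a=0$ reads
\begin{equation}\label{constraint}
\nabla_sb_0+f=-y_0+O\big(r^2(|b|+|\nabla b|)\big).
\end{equation}
Consequently
\[\int|\nabla_sb_0|^2-|\nabla_sb_0+f|^2=\int|f|^2+2\ip f{y_0}+O(\mathcal B)\geq\int\tfrac56|f|^2+2\eta\ip f{b_0}-C\mathcal B .\]
Let $p(s)\geq0$ be the difference between the two sides of \eqref{S1} for $b_T(s,\cdot)$. If $C_1$ is large enough, then $\Theta:=\ip{w\psi}{H\psi}+C_1\mathcal B$ satisfies
\begin{multline}\label{Theta}
\Theta\geq\mathcal B+\int\Big(|\nabla_sb_T|^2+\tfrac12|f|^2\Big)+\int p\,\dd s\\
+\int\Big(|\nabla^Sb_0|^2+2\eta\ip{b_0}f+\eta(4-\eta)|b_T|^2\Big).
\end{multline}

\emph{Coercivity.} On each sphere, $\int\ip{b_0}f=-\int\ip{\nabla^Sb_0}{b_T}$. Since $\eta(4-\eta)\geq\eta^2$, the last integral in \eqref{Theta} is nonnegative. Each of the four terms is therefore at most $\Theta$. Set
\[J=\int\Big|\int_{\Sp}\ip{b_0}f\Big|\,\dd s,\qquad Q=\int|\nabla^Sb_0|^2+\eta|b|^2 .\]
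The last integral in \eqref{Theta} gives $\int(|\nabla^Sb_0|^2+2\eta|b_T|^2)\leq\Theta+4J$. Multiplying \eqref{constraint} by $b_0$ and integrating gives $\int\eta|b_0|^2\leq J+C\mathcal B$. Hence $Q\leq5J+C\Theta$.

To estimate $J$, use \eqref{S2} for $0\leq s\leq\ell$ and the Cauchy--Schwarz inequality on the ends:
\[J\leq(2\Theta Q)^{1/2}+C\epsilon_1Q+C\Theta .\]
It follows that $Q\leq C\Theta$. The definition of $p$ now controls $\int\eta|\nabla^Sb_T|^2$, and \eqref{constraint} controls $\int\eta|\nabla_sb_0|^2$. Thus $\int\eta(|b|^2+|\nabla b|^2)\leq C\Theta$. The term $\mathcal N(b)$ in $\Theta$ is absorbed by \eqref{Nb}.
\end{proof}

\subsection{A uniform bound on martingale increments}
\begin{lemma}\label{lem:mart}
For each $n$, let $\mathcal M_n$ be a family of at most $Ce^{9n}$ continuous local martingales on $[0,\tau)$. Almost surely, for all large $n$, all $M\in\mathcal M_n$ and all $t<t'<\tau$ with $\langle M\rangle_{t'}\leq e^n$,
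\[|M_{t'}-M_t|^2\leq Cn\big(\langle M\rangle_{t'}-\langle M\rangle_t+e^{-10n}\big).\]
\end{lemma}
\begin{proof}
By stopping at $\tau_j$ and using the Dambis--Dubins--Schwarz theorem, the probability of failure for one $M$ is at most the corresponding probability for a Brownian motion on $[0,e^n]$. Take a grid of mesh $e^{-10n}$. Consider the $O(e^{22n})$ increments between grid points and the oscillations within single cells. Each of them exceeds $(C'n\times\text{length})^{1/2}$ with probability at most $4e^{-C'n/8}$. For large $C'$, a union bound and the Borel--Cantelli lemma conclude.
\end{proof}

\subsection{Local solvability}
The drift in \eqref{SYM} is degenerate along gauge orbits. We use the Donaldson--DeTurck device \cite{DK}, with the noise rotated by the gauge transformation as in \cite{CCHS2}.

\begin{proposition}\label{pro:local}
Let $A_0$ be an $\mathcal F_0$-measurable smooth connection.
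\begin{enumerate}
\item[(i)] Two local solutions of \eqref{SYM} agree as long as both are defined.
\item[(ii)] For every $\mathcal F_0$-measurable smooth gauge transformation $u_0$, there is a local solution $(A,\tau')$ with the following property. If $\|u_0\cdot A_0-\Ar\|_{W^{1,4}}\leq K$ almost surely, then $\PP(\tau'\leq\theta)\leq C_K\theta^2$ for all $\theta>0$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{The regulator.} For $A=\Ar+b$, put $\Sigma(b)=\nu e^{-\kappa\Delta_A}$. Let $\Delta_0=\Delta_{\Ar}$ and $\nabla_0=\nabla_{\Ar}$, so that $\Delta_A-\Delta_0=b*\nabla_0+\nabla_0b+b*b$.

If $b\in H^\alpha$ with $\alpha\geq7/4$, this operator maps $H^\gamma$ to $H^{\gamma-3/2}$ for $0\leq\gamma\leq\alpha$. Apply elliptic regularity to all the Hilbert--Schmidt operators $\Delta_A^je^{-\kappa\Delta_A}$, by induction on $\gamma$. This shows that
\begin{equation}\label{Sig1}
\Sigma:H^\alpha\to\HS(L^2,H^{\alpha+1/2})\quad\text{is bounded on bounded sets.}
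\end{equation}
For $b\in W^{1,4}$, the same argument through the spaces $H^1$, $W^{2,3/2}$ and $H^2$ shows that
\begin{equation}\label{Sig2}
\Sigma:W^{1,4}\to\HS(L^2,H^2)\quad\text{is bounded on bounded sets.}
\end{equation}

On bounded subsets of $H^4$ we also have
\begin{equation}\label{Sig3}
\|\Sigma(b_1)-\Sigma(b_2)\|_{\HS(L^2,H^j)}\leq C\|b_1-b_2\|_{H^j},\qquad j\in\{0,4\}.
\end{equation}
Indeed, with the obvious notation, the difference equals
\[-\nu\int_0^\kappa e^{-(\kappa-t)\Delta_1}(\Delta_1-\Delta_2)e^{-t\Delta_2}\,\dd t,\qquad\Delta_1-\Delta_2=\nabla_1^*\circ z+z^*\circ\nabla_2,\]
where $z=\nabla_1-\nabla_2$ is a multiplication operator.

For $j=4$, note that the norm $\|(1+\Delta_i)^{\gamma/2}\cdot\|_2$ is equivalent to that of $H^\gamma$ for $-1\leq\gamma\leq4$. When $t\geq\kappa/2$, factor the integrand through $L^2\to H^4\to H^3\to H^4$. The first map is Hilbert--Schmidt, and the last has norm $O((\kappa-t)^{-1/2})$. When $t\leq\kappa/2$, factor it through $L^2\to L^2\to H^{-1}\to H^4$, where the last map is Hilbert--Schmidt.

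For $j=0$ and $t\geq\kappa/2$, the operators $e^{-t\Delta_2}$ and $\nabla_2e^{-t\Delta_2}$ map $L^2$ to $L^\infty$. Their compositions with $z$ and $z^*$ thus have Hilbert--Schmidt norm at most $C\|z\|_2$, and the remaining factor has norm $O((\kappa-t)^{-1/2})$. For $t\leq\kappa/2$, take adjoints.

\emph{Uniqueness.} We have $\ip b{Hb}\geq-C\|F\|_\infty\|b\|_2^2$. Hence, on bounded subsets of $H^4$,
\[\ip{A_1-A_2}{\psi_1-\psi_2}\geq-C\|A_1-A_2\|_2^2 .\]
Statement (i) follows from It\^o's formula for $\|A_1-A_2\|_2^2$, \eqref{Sig3}, localisation and Gronwall's lemma.

\emph{Existence.} Through a faithful orthogonal representation, regard gauge transformations as sections of a bundle of matrices. Extend $\Ad_u$ to all such sections $u$ as a polynomial in $u$ that preserves $\ad P$. With $A'=\Ar+b$ and $\xi=D_{\Ar}^*b$, consider
\[\dd b=-(D_{A'}^*F_{A'}+D_{A'}\xi)\,\dd t+\Sigma(b)\Ad_u\dd W,\qquad\partial_tu=\xi u,\]
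with $A'(0)=u_0\cdot A_0$ and $u(0)=u_0$. The drift of $b$ is $-\Delta_0b+\mathcal P(b)$, where $\mathcal P(b)$ is the sum of $b*\nabla_0b$ and a cubic polynomial in $b$.

The map $\mathcal P:H^4\to H^3$ is locally Lipschitz. Together with \eqref{Sig3}, this allows the usual truncation and fixed point argument \cite{DPZ} in $H^4\times H^3$. We obtain a maximal solution with lifetime $\tau'$. The equation for $u$ is linear and preserves the gauge group. Hence $\Ad_u$ is an isometry of $L^2$, and $\|b\|_{H^4}$ is unbounded on $[0,\tau')$ if $\tau'<\infty$.

Now stop $b$ at a finite time, or earlier when its $W^{1,4}$ norm reaches a given level. Until then $\mathcal P(b)$ is bounded in $L^3$. By \eqref{Sig2} and the mild formulation, $b$ is almost surely bounded in $H^{7/4}$. For $\alpha\geq7/4$, the map $\mathcal P$ sends bounded sets of $H^\alpha$ to bounded sets of $H^{\alpha-3/2}$. So \eqref{Sig1} and the mild formulation improve boundedness in $H^\alpha$ to boundedness and continuity in $H^{\alpha+1/4}$. By induction $b$ is smooth, and so is $u$. This also shows that $\|b\|_{W^{1,4}}$ is unbounded on $[0,\tau')$ if $\tau'<\infty$.

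Since $u$ is $C^1$ in time and $\Delta_{u\cdot A}\Ad_u=\Ad_u\Delta_A$, the connection $A=u^{-1}\cdot A'$ solves \eqref{SYM}.

\emph{The lifetime.} For $t\leq1$, let $C_0\geq1$ bound $e^{-t\Delta_0}$ on $W^{1,4}$. The same semigroup maps $L^3$ to $W^{1,4}$ with norm $O(t^{-2/3})$. Stop $b$ when $\|b\|_{W^{1,4}}=C_0K+1$. On $[0,\theta]$ the drift convolution is at most $C_K\theta^{1/3}$ in $W^{1,4}$. By \eqref{Sig2} and the maximal inequality for contraction semigroups \cite{DPZ}, the supremum of the stochastic convolution in $H^2\subset W^{1,4}$ has fourth moment at most $C_K\theta^2$. Markov's inequality gives (ii) for small $\theta$, which is enough.
\end{proof}

\section{Proof of Theorem \ref{thm:curv}}\label{sec:curv}
\subsection{Step 1: a priori estimates}
We have $F_{A+b}=F+Db+\frac12[b\wedge b]$, and the tension of $A+b$ is $\psi+Hb+b*\nabla b+b*b*b$. For deterministic Lipschitz functions $h,w$ on $X$, It\^o's formula gives
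\begin{align}
\dd\,\frac12\int_Xh|F|^2&=\Big(-\int_Xh|\psi|^2+\ip{\iota_{\nabla h}F}\psi+\int_Xhq\Big)\dd t+\dd M^h,\label{ito1}\\
\dd\,\frac12\int_Xw|\psi|^2&=\Big(-\ip{w\psi}{H\psi}+\ip{w\psi}{\sigma*\nabla\sigma}+\frac12\int_Xw|H\sigma|^2\Big)\dd t+\dd\tilde M^w,\label{ito2}
\end{align}
where $q=\frac12|D\sigma|^2+F*\sigma*\sigma$ and
\[\dd M^h=\sum_k\ip{hF}{D\sigma_k}\dd B_k,\qquad\dd\tilde M^w=\sum_k\ip{w\psi}{H\sigma_k}\dd B_k .\]
These are the counterparts of the identities of \cite{Ho} for the local energy and the tension. Lemma \ref{lem:noise} gives
\begin{equation}\label{coef}
\|q\|_2+\|\sigma*\nabla\sigma\|_2+\|H\sigma\|_2+\|D\sigma\|_4^2\leq C(1+\|F\|_2).
\end{equation}

For $h=1$ we have $\dd M^1=\sum_k\ip\psi{\sigma_k}\dd B_k$, so $\dd\langle M^1\rangle\leq C\|\psi\|_2^2\,\dd t$. Localisation, the Burkholder--Davis--Gundy inequality and Young's inequality then give \eqref{energy}, with time restricted to $[0,T]\cap[0,\tau)$. Thus, almost surely on $\{\tau<\infty\}$,
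\begin{equation}\label{path}
\Lambda:=1+\sup_{t<\tau}\|F(t)\|_2<\infty,\qquad\int_0^\tau\big(1+\|\psi\|_2^2\big)\dd t<\infty .
\end{equation}
From now on we argue on this event, discarding null sets when needed. The symbol $\lesssim$ allows the constant to depend on $\Lambda$. By \eqref{coef},
\begin{equation}\label{QV}
\dd\langle M^h\rangle\lesssim\|hF\|_{4/3}^2\,\dd t,\qquad\dd\langle\tilde M^w\rangle\lesssim\|w\psi\|_2^2\,\dd t .
\end{equation}

Since $L^{4/3}\subset H^{-1}$, the pointwise products $F\cdot D\sigma_k$ satisfy
\[\sum_k\|F\cdot D\sigma_k\|_{H^{-1}}^2\leq C\|F\|_2^2\|D\sigma\|_4^2\lesssim1 .\]
Hence $M^h$ is the pairing of $h$ with a single $H^{-1}$-valued local martingale $\mathbf M$, and $\mathbf M_t$ converges as $t\nearrow\tau$. In particular \eqref{ito1} holds for all $h$ simultaneously. Together with \eqref{path}, it shows that the measures $|F(t)|^2\,\dd\mathrm{vol}$ converge weakly to a finite measure $\mu$ as $t\nearrow\tau$.

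Fix a smooth function $0\leq\zeta\leq1$, equal to $1$ on $[\frac14,4]$ and supported in $[\frac18,8]$. For small $\varrho>0$, define the annular energy
\[\mathbf e(x,\varrho,t)=\int_X\zeta\big(\operatorname{dist}(x,\cdot)/\varrho\big)|F(t)|^2 .\]
These weights are bounded in $H^1$ and have gradient $O(1/\varrho)$. If $t\leq t'<\tau$ and $t'-t\leq\varrho^2$, then \eqref{ito1} gives
\begin{equation}\label{LE}
|\mathbf e(x,\varrho,t')-\mathbf e(x,\varrho,t)|\lesssim\int_t^\tau(1+\|\psi\|_2^2)+\Big(\int_t^\tau\|\psi\|_2^2\Big)^{1/2}+\|\mathbf M_{t'}-\mathbf M_t\|_{H^{-1}} .
\end{equation}
The right side tends to zero as $t\nearrow\tau$, uniformly in $x$, $\varrho$ and $t'$.

\subsection{Step 2: a regularity criterion}
Given $\epsilon>0$, call $x\in X$ \emph{$\epsilon$-regular} if there are $\varrho_1>0$ and $t_*<\tau$ such that $\mathbf e(x,\varrho,t)\leq\epsilon^2$ for all $\varrho\leq\varrho_1$ and all $t\in[t_*,\tau)$.

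\begin{lemma}\label{lem:crit}
If $\epsilon$ is smaller than a constant depending only on $X$ and $P$, and every point is $\epsilon$-regular, then the conclusion of Theorem \ref{thm:curv} holds.
\end{lemma}
\begin{proof}
Let $b$ be a form supported in $B(x,\varrho_1)$, and let $t\geq t_*$. The Sobolev inequality on dyadic annuli and Hardy's inequality give
\[\int_X|F||b|^2\leq C\epsilon\int_X\big(|\nabla b|^2+r^{-2}|b|^2\big)\leq C\epsilon\|\nabla b\|_2^2 .\]
Choose a finite partition of unity $\sum\chi_i^2=1$ subordinate to such balls. For $t$ close to $\tau$ and every form $b$, we get
\[\int_X|F||b|^2\leq C\epsilon\|\nabla b\|_2^2+C'\|b\|_2^2 ,\]
where only $C'$ depends on the path.

By the Weitzenb\"ock formulas and the identities $D^*\psi=0$ and $DF=0$, we obtain for small $\epsilon$
\[\ip\psi{H\psi}\geq-C''\|\psi\|_2^2,\qquad\|\nabla F\|_2^2\leq2\|\psi\|_2^2+C''\|F\|_2^2 .\]
By \eqref{path} and \eqref{QV}, $\tilde M^1$ has finite quadratic variation on $[0,\tau)$, so it is bounded there. Then \eqref{ito2} with $w=1$ and \eqref{path} show that $\|\psi\|_2$ is bounded. Hence so are $\|\nabla F\|_2$ and $\|F\|_4$.
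\end{proof}

\subsection{Step 3: almost conservation of the second moment}
For each $n\in\mathbb N$, fix a deterministic $e^{-2n}$-dense set $X_n\subset X$ with at most $Ce^{8n}$ points. For an integer $L\geq2$, put
\begin{equation}\label{scales}
\lambda=e^{-n},\qquad R=\lambda e^L,\qquad\rho=\lambda e^{2L},\qquad\text{so that}\quad R^4=\lambda^2\rho^2 .
\end{equation}
Let $0\leq\vartheta\leq1$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. With $r$ the distance to $x\in X_n$, the second moment is
\[V_L(t)=\frac12\int_Xh|F(t)|^2,\qquad h=r^2\vartheta(r/R).\]

\begin{proposition}\label{pro:moment}
There is a deterministic $\epsilon_*>0$ with the following property. Almost surely on $\{\tau<\infty\}$, there are $n_0$ and $\delta_0\in(0,1]$ such that the statement below holds.

Let $n\geq n_0$, $x\in X_n$, $L\geq2$ with $n\rho^3\leq1$, and $t_0<t_1<\tau$. Suppose that $A(t)$ has an $\epsilon_*$-neck on $[\lambda,\sqrt\rho]$ around $x$ for every $t\in[t_0,t_1]$, and that
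\[\delta:=\rho+\rho^2\|\psi(t_0)\|_2^2+n\int_{t_0}^{t_1}\big(1+\|\psi\|_2^2\big)\dd t\leq\delta_0 .\]
Then
\begin{equation}\label{moment}
|V_L(t_1)-V_L(t_0)|\lesssim\lambda^2\Big(\delta+\frac{t_1-t_0}{\rho^2}+e^{-L}\Big).
\end{equation}
\end{proposition}

The times $t_0,t_1$ need not be stopping times.

\begin{proof}
We use the notation of Section \ref{sec:neck} with $\ell=2L$, and put $\theta=t_1-t_0$. We take $\epsilon_*\leq\min(e^{-2},\epsilon_1/20)$. Then
\[L\leq n,\qquad n\theta\leq\delta\leq1,\qquad R^4\leq\lambda^2\delta,\qquad e^2\rho\leq\sqrt\rho .\]

\emph{The weights.} On $[-2,2L+2]$, with the convention $1/0=\infty$, let
\[\eta_1=\min\Big\{2,\ e^{-s}+\frac1{2(L-s)_+}\Big\},\qquad\varphi_1=\int_L^s\eta_1,\qquad w=r^4\chi^2e^{-2\varphi_1}.\]
Uniformly in $L$,
\[e^{-2\varphi_1}\asymp\big(1+(L-s)_+\big)e^{-4(s-L)_+},\qquad\eta_1e^{-2\varphi_1}\geq ce^{-4(s-L)_+}.\]
In particular $c\chi^2\min(r,R)^4\leq w\leq CR^4$. Next, let
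\[\eta_2=\min\{1,\ m+e^{-|s-L|}\},\qquad\varphi_2=-\Big|\int_L^s(2-\eta_2)\Big|,\qquad v=\chi e^{\varphi_2}.\]
The integral of $\eta_2$ is bounded independently of $L$, so $e^{\varphi_2}\asymp e^{-2|s-L|}$. Both $\eta_1$ and $\eta_2$ are at least $cm$, and they vary by a factor of at most $10$ on unit intervals. Finally, let
\[k(s)=\big(1-\vartheta(s-L+1)\big)\int_s^\infty r^2|(v^2)'|\,\dd s' .\]
This function is supported in $\{R\leq r\leq e^2\rho\}$. Since $v$ is nonincreasing for $s\geq L$,
\begin{equation}\label{kprop}
0\leq k\leq Cr^2v^2\leq C\frac{R^4}{r^2},\qquad r^{-2}k'=(v^2)'\quad\text{for }s\geq L+1 .
\end{equation}

The weights $h,w,k$ depend only on $(n,x,L)$ and are uniformly bounded. Let $\mathcal M_n$ consist of $M^h$, $\tilde M^w$ and $M^k$ for all the relevant $x$ and $L$. By \eqref{path} and \eqref{QV}, their quadratic variations are at most $e^n$ for large $n$. Lemma \ref{lem:mart} thus provides $n_0$ such that, for $n\geq n_0$,
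\begin{equation}\label{incr}
|M_{t'}-M_t|\leq C\sqrt n\,\big(\langle M\rangle_{t'}-\langle M\rangle_t\big)^{1/2}+C\lambda^2\rho\qquad(M\in\mathcal M_n,\ t<t'<\tau).
\end{equation}
The rest of the proof is pathwise.

\emph{Decay of the tension.} Put
\[Z(t)=\int_Xw|\psi|^2,\qquad Y(t)=\int_\cyl\chi^2e^{-4(s-L)_+}|a|^2 .\]
By \eqref{cyl2} and \eqref{scales},
\[Z\geq c_1\lambda^2\int_\cyl\chi^2m^{-2}|a|^2,\qquad Z(t_0)\leq C\lambda^2\delta .\]
Let $[t_0,t^*]$ be the largest initial subinterval of $[t_0,t_1]$ on which $Z\leq c_1\epsilon_*^2\lambda^2$, and let $\bar Z$ be the maximum of $Z$ there. Corollary \ref{cor:neck}(ii) applies on this interval. If $\epsilon_*$ is small enough, it shows that $\eta_1$ and $\eta_2$ are admissible and that Lemma \ref{lem:T} applies to $\eta_1$. The contribution of the ends in that lemma is at most $C(L\lambda^2+e^{-4L}\rho^2)\|\psi\|_2^2$. Therefore
\[\ip{w\psi}{H\psi}\geq cY-Cn\lambda^2\|\psi\|_2^2 .\]
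Since $\|w\psi\|_2^2\leq CR^4Z$, we deduce from \eqref{ito2}, \eqref{coef}, \eqref{QV} and \eqref{incr} that
\[\bar Z+\int_{t_0}^{t^*}Y\lesssim\lambda^2\delta+\theta\big(R^2\bar Z^{1/2}+R^4\big)+\big(n\theta R^4\bar Z\big)^{1/2}.\]
By Young's inequality, the left side is $\lesssim\lambda^2\delta$. If $\delta_0$ is small in terms of $\Lambda$, continuity of $Z$ forces $t^*=t_1$. We have proved
\begin{equation}\label{decayT}
\int_{t_0}^{t_1}Y\,\dd t\lesssim\lambda^2\delta,\qquad\sup_{t_0\leq t\leq t_1}\|F(t)\|_{L^2(\cyl_s)}\leq Cm(s).
\end{equation}

\emph{Decay of the curvature.} Put $U(t)=\int_\cyl\eta_2v^2|F|^2$. We apply Lemma \ref{lem:F} with $\eta_2$ and $\varphi_2$. The function $(v^2)'-r^{-2}k'$ vanishes for $s\geq L+1$, and is bounded by $C\chi e^{2\varphi_2}$ elsewhere. Moreover $\eta_2^{-1}e^{2\varphi_2}\leq C$. Young's inequality therefore allows us to replace $(v^2)'$ by $r^{-2}k'$ in \eqref{Fsharp}. On the ends, $e^{2\varphi_2}\asymp\lambda^2/\rho^2$. Using \eqref{cyl2}, we obtain
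\[cU\leq-\ip{\iota_{\nabla k}F}\psi+CY+C\frac{\lambda^2}{\rho^2}.\]
The first term on the right also appears in \eqref{ito1} with the weight $k\geq0$. Integrating in time, and dropping the terms with a favourable sign, we get
\begin{equation}\label{intU}
\int_{t_0}^{t_1}U\lesssim\int_Xk|F(t_0)|^2+\theta\|k\|_2+|M^k_{t_1}-M^k_{t_0}|+\lambda^2\Big(\delta+\frac\theta{\rho^2}\Big).
\end{equation}

By Corollary \ref{cor:neck}(i) with $K=e^L$ and $r_+=\sqrt\rho$, the first term is at most $C\lambda^2(e^{-L}+\delta)$. The second is at most $C\theta R^4\sqrt L\leq C\lambda^2\delta$. For the third, \eqref{kprop} and $\eta_2\geq cr/\rho$ give $k\leq CR^2(\rho/r)^{1/2}\eta_2^{1/2}v$. H\"older's inequality then gives $\|kF\|_{4/3}\leq CR^2\rho\,U^{1/2}$, so that
\[|M^k_{t_1}-M^k_{t_0}|\lesssim\Big(nR^4\rho^2\int_{t_0}^{t_1}U\Big)^{1/2}+\lambda^2\rho .\]
Now $nR^4\rho^2=\lambda^2n\rho^4\leq\lambda^2\rho$. Absorbing the integral of $U$ in \eqref{intU}, we arrive at
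\begin{equation}\label{decayF}
\int_{t_0}^{t_1}U\,\dd t\lesssim\lambda^2\Big(\delta+\frac\theta{\rho^2}+e^{-L}\Big).
\end{equation}

\emph{The second moment.} We estimate the four terms on the right of \eqref{ito1} for $h=r^2\vartheta(r/R)$. First,
\[\int_Xh|\psi|^2\leq\lambda^2\|\psi\|_2^2+CY,\qquad\int_X|hq|\lesssim\|h\|_2\leq CR^4 .\]

Next, consider the stress-energy tensor $S_{ij}=\iota_iF\cdot\iota_jF-\frac12|F|^2g_{ij}$. It is traceless in dimension four, and the Bianchi identity gives $\nabla^iS_{ij}=-\psi\cdot\iota_jF$. Hence
\[\ip{\iota_{\nabla h}F}\psi=\int_X\nabla^2h:S .\]
The Hessian of $h$ is bounded, and it equals $2g+O(r^2)$ for $r\leq R$. By \eqref{decayT}, we have $\|F\|_{L^2(\cyl_s)}\leq C\lambda/r$ for $\lambda\leq r\leq2R$. It follows that
\[|\ip{\iota_{\nabla h}F}\psi|\leq CU+C\int_{r<R}r^2|F|^2\lesssim U+n\lambda^2 .\]

The same bound on annuli, with H\"older's inequality, gives $\|hF\|_{4/3}\lesssim\lambda^3+\lambda R^2\leq2\lambda^2\rho$. So \eqref{QV}, \eqref{incr} and $n\theta\leq1$ give $|M^h_{t_1}-M^h_{t_0}|\lesssim\lambda^2\rho$. Integrating \eqref{ito1} and using \eqref{decayT} and \eqref{decayF}, we obtain \eqref{moment}.
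\end{proof}

\subsection{Step 4: the end of the proof}
Fix $\epsilon\leq\epsilon_*/2$ small enough for Lemma \ref{lem:crit}, and fix a path for which all the preceding statements hold. Suppose, for a contradiction, that some $x_*\in X$ is not $\epsilon$-regular. Write $\mathbf e(\varrho,t)=\mathbf e(x_*,\varrho,t)$. Choose $\varrho_1\leq\epsilon$ so small that
\[\mu\big(\overline B(x_*,8\varrho_1)\setminus\{x_*\}\big)\leq\epsilon^2/4,\]
and define
\[T(\lambda)=\sup\Big\{t<\tau:\ \max_{e^{-2}\lambda\leq\varrho\leq\varrho_1}\mathbf e(\varrho,t)\geq\epsilon^2\Big\}.\]
Since $x_*$ is not regular, $T(\lambda)$ is defined for small $\lambda$ and tends monotonically to $\tau$ as $\lambda\searrow0$. The convergence to $\mu$ gives $T(\lambda)<\tau$.

The maximum above equals $\epsilon^2$ at time $T(\lambda)$ and is smaller afterwards. So for $t\in[T(\lambda),\tau)$, the connection has an $\epsilon$-neck on $[\lambda,e^{-2}\varrho_1]$ around every point at distance at most $\lambda/100$ from $x_*$.

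\begin{claim}\label{clm}
There is $K\geq8$ such that, for all small $\lambda$,
\[\mathbf e(\varrho,t)\leq\epsilon^2/2\qquad\text{whenever }T(\lambda)\leq t<\tau\text{ and }K\lambda\leq\varrho\leq\varrho_1 .\]
\end{claim}
\begin{proof}
If $t+\varrho^2\geq\tau$, let $t'\nearrow\tau$ in \eqref{LE} and use the choice of $\varrho_1$.

Otherwise $\varrho^2<\tau-T(\lambda)=o(1)$, and there is $t'\in[t,t+\varrho^2]$ with
\[\varrho^2\|\psi(t')\|_2^2\leq\int_{T(\lambda)}^\tau\|\psi\|_2^2=o(1).\]
Corollary \ref{cor:neck}(i), applied with $R=\varrho$ and divided by $\varrho^2$, gives $\mathbf e(\varrho,t')\leq C\lambda^2/\varrho^2+o(1)$. For large $K$, the claim follows from \eqref{LE}.
\end{proof}

\emph{Choice of a time interval.} We use three parameters, to be fixed at the end: a number $\gamma\in(0,1)$, and integers $j,L_*$ with $e^{j-2}\geq K$ and $e^{L_*}\geq9K$. Let
\[T_n=T(e^{-n}),\qquad I_n=[T_n,T_{n+j}],\qquad\mathcal D_n=\int_{I_n}\big(1+\|\psi\|_2^2\big)\dd t .\]
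By \eqref{path}, $\sum_n\mathcal D_n<\infty$. Since $\sum1/n$ diverges, there is a subsequence along which
\begin{equation}\label{nD}
n\mathcal D_n\to0 .
\end{equation}
From now on $n$ belongs to this subsequence and $\lambda=e^{-n}$. The symbol $o(\cdot)$ refers to $n\to\infty$ with $\gamma,j,L_*$ fixed. All second moments are centred at a point $x_n\in X_n$ within distance $e^{-2n}$ of $x_*$.

Pick $\varrho_n\in[e^{-2}\lambda,\varrho_1]$ with $\mathbf e(\varrho_n,T_n)=\epsilon^2$. Claim \ref{clm} gives $\varrho_n<K\lambda$. Applied at the scale $e^{-j}\lambda$, it also gives $\mathbf e(\varrho_n,T_{n+j})\leq\epsilon^2/2$. By \eqref{LE}, it follows that for large $n$
\begin{equation}\label{long}
|I_n|>\varrho_n^2\geq e^{-4}\lambda^2 .
\end{equation}

\emph{A chain of good times.} For $L\geq L_*$, let
\[\rho(L)=\lambda e^{2L},\qquad\theta(L)=\rho(L)^2\Big(\frac\gamma n+\rho(L)\Big).\]
Then $\theta(L+1)\leq e^6\theta(L)$ and $\theta(L_*)=o(\lambda^2)$. By \eqref{long}, there is a largest $L^*\geq L_*$ such that $2\sum_{L=L_*}^{L^*}\theta(L)\leq|I_n|$. Let $L_0,\dots,L_N$ be the sequence
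\[L_*,\ L_*+1,\ \dots,\ L^*,\ L^*,\ \dots,\ L_*+1,\ L_* .\]
Divide $I_n$ into consecutive intervals $J_0,\dots,J_N$ whose lengths are proportional to the numbers $\theta(L_i)$. Then $\theta(L_i)\leq|J_i|\leq C\theta(L_i)$. In the interior of each $J_i$, choose $t_i$ such that
\[|J_i|\,\|\psi(t_i)\|_2^2\leq\int_{J_i}\|\psi\|_2^2\,\dd t .\]

Write $\rho_i=\rho(L_i)$. We have $n\rho_i^3\leq n|I_n|\leq n\mathcal D_n=o(1)$. In particular $N\leq n$ and $\sum_i\rho_i=o(1)$. By \eqref{nD},
\begin{equation}\label{sums}
\sum_{i\leq N}\rho_i^2\|\psi(t_i)\|_2^2\leq\frac{n\mathcal D_n}\gamma=o(1),\qquad\sum_{i<N}\frac{t_{i+1}-t_i}{\rho_i^2}\leq C\sum_{i<N}\Big(\frac\gamma n+\rho_i\Big)\leq C\gamma+o(1).
\end{equation}
Thus, for large $n$, Proposition \ref{pro:moment} applies on every $[t_i,t_{i+1}]$ with $L=L_i$, and the corresponding numbers $\delta$ have sum $o(1)$.

At the time $t_i$ we must change the cut-off from $L_{i-1}$ to $L_i$. The difference of the two weights is supported in $\{e^{L_i-1}\lambda\leq r\leq2e^{L_i+1}\lambda\}$. Corollary \ref{cor:neck}(i), with $r_+=\sqrt{\rho_i}$, gives
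\[|V_{L_i}(t_i)-V_{L_{i-1}}(t_i)|\leq C\lambda^2\big(e^{-L_i}+\rho_i^2\|\psi(t_i)\|_2^2+\rho_i\big).\]
Adding these bounds to \eqref{moment} along the chain, we obtain
\begin{equation}\label{chain}
|V_{L_*}(t_N)-V_{L_*}(t_0)|\lesssim\lambda^2\big(\gamma+e^{-L_*}+o(1)\big).
\end{equation}

\emph{Conclusion.} Since $t_0-T_n=o(\lambda^2)$, estimate \eqref{LE} gives $\mathbf e(\varrho_n,t_0)\geq\epsilon^2/2$. The corresponding annulus lies in $\{\varrho_n/9\leq r\leq e^{L_*}\lambda\}$, where $r$ is the distance to $x_n$. Hence
\begin{equation}\label{start}
V_{L_*}(t_0)\geq c\epsilon^2\lambda^2 .
\end{equation}

Similarly, $T_{n+j}-t_N=o(\lambda^2)$. By \eqref{LE}, $A(t_N)$ therefore has an $\epsilon_*$-neck on $[e^{-j}\lambda,\sqrt{\rho_N}]$ around $x_n$. Use the energy bound on $\{r\leq e^{-j}\lambda\}$, and Corollary \ref{cor:neck}(i) outside this ball. With \eqref{sums}, we get
\begin{equation}\label{finish}
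V_{L_*}(t_N)\lesssim e^{-2j}\lambda^2+\lambda^2\big(\rho_N^2\|\psi(t_N)\|_2^2+\rho_N\big)=\lambda^2\big(e^{-2j}+o(1)\big).
\end{equation}

Combine \eqref{chain}, \eqref{start} and \eqref{finish}, divide by $\lambda^2$, and let $n\to\infty$. This gives
\[\epsilon^2\lesssim\gamma+e^{-L_*}+e^{-2j},\]
with a constant independent of $\gamma$, $L_*$ and $j$. The inequality is false for small $\gamma$ and large $L_*,j$. Hence every point is $\epsilon$-regular, and Theorem \ref{thm:curv} follows from Lemma \ref{lem:crit}.\qed

\section{Proof of Theorem \ref{thm:global}}\label{sec:global}
\subsection{The maximal solution and a choice of gauge}
By Proposition \ref{pro:local}, local solutions exist and any two of them can be glued together. The essential supremum of their lifetimes is thus the limit of an increasing sequence of lifetimes. This defines a maximal solution $(A,\tau)$, of which every local solution is a restriction.

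We use Uhlenbeck's compactness theorem in the following form.

\begin{theorem}[\cite{Uh}]\label{thm:Uh}
For every $K$ there is $K'$ such that every smooth connection $A$ on $P$ with $\|F_A\|_4\leq K$ admits a $W^{2,4}$ gauge transformation $u$ with $\|u\cdot A-\Ar\|_{W^{1,4}}<K'$.
\end{theorem}

The group of $W^{2,4}$ gauge transformations acts continuously on $W^{1,4}$ connections, and it has a countable dense subset of smooth elements. Taking the first element of this subset that satisfies the inequality, we may assume that $u$ is smooth and depends measurably on $A$.

\subsection{Conclusion}
Fix $K\geq1$ and $\theta\in(0,1)$. For a deterministic time $t$, consider the $\mathcal F_t$-measurable event
\[\Gamma_t=\{t<\tau,\ \|F(t)\|_4\leq K\}.\]
Apply Proposition \ref{pro:local}(ii) from time $t$. As initial connection take $A(t)$ on $\Gamma_t$, with the gauge transformation chosen above, and take $\Ar$ with the identity elsewhere. The resulting solution has a lifetime $\tau'$ with $\PP(\tau'\leq\theta)\leq C_K\theta^2$, where $C_K$ does not depend on $t$.

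On $\Gamma_t$ this solution can be concatenated with $A$. Maximality gives $\tau\geq t+\tau'$ there, so
\[\PP\big(\Gamma_t\cap\{\tau\leq t+\theta\}\big)\leq C_K\theta^2 .\]
Summing over $t\in\theta\mathbb Z\cap[0,K]$, we find
\[\PP\Big(\tau\leq K,\ \sup_{t<\tau}\|F(t)\|_4\leq K\Big)\leq C_K(K+1)\theta .\]
Let $\theta\to0$ and then $K\to\infty$. Almost surely on $\{\tau<\infty\}$, the norm $\|F\|_4$ is therefore unbounded on $[0,\tau)$.

By Lemma \ref{lem:noise} and Theorem \ref{thm:curv}, the same norm is almost surely bounded on that event. Hence $\PP(\tau<\infty)=0$. Estimate \eqref{energy} was obtained in Step 1 of Section \ref{sec:curv}, so the proof is complete.\qed

\end{document}
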